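\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
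\DeclareMathOperator{\OO}{O}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title{Kobayashi's conjectures on Clifford--Klein forms\\ over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A conjecture of T.~Kobayashi, posed over $\R$, predicts that a homogeneous space of reductive type has a compact Clifford--Klein form only if it has a standard one. We show that this statement is false over every $p$-adic field, and we solve the space form problem over $\Q_2$ in dimension at least six. In the opposite direction, we prove that $\SL(n)/\SL(m)$, $n>m\geq 2$, and a large class of similar spaces have no Clifford--Klein form even of finite volume, over $\R$ as well as over $p$-adic fields. The existence results come from tilings of the null cone of a quadratic form, and the finite-volume result from the decay of spherical functions.
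\end{abstract}

\section{Introduction}

When a discrete subgroup $\Gamma$ of $G$ acts properly and freely on a homogeneous space $G/H$, the manifold $\Gamma\bs G/H$ is called a Clifford--Klein form. For noncompact $H$, the systematic search for compact Clifford--Klein forms began with Kobayashi \cite{Kob89}. It has produced many obstructions (e.g.\ \cite{Zim94}, \cite{Ben96}, \cite{Mar97}, \cite{Tho15}, \cite{Mor19}, \cite{KT24}, \cite{KMT26}) and few examples. Part of the theory has been developed over arbitrary local fields (\cite{Ben96}, \cite{Kas08}, \cite{Kas10}).

Throughout, $F$ is a local field of characteristic $0$. Algebraic groups are defined over $F$, and we use the same letter for a group and for its group of $F$-points. We say that $G/H$ is of reductive type if $H\subset G$ are connected reductive groups. Suppose that a reductive subgroup $L$ of $G$ acts properly and cocompactly on $G/H$. Then a torsion-free uniform lattice of $L$ gives a compact Clifford--Klein form, and such forms are called standard. The central conjecture of the subject, which Kobayashi stated for $F=\R$, is the following.

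\begin{conj}[{\cite[Conj.~4.3]{Kob01}}]\label{conj}
If a homogeneous space of reductive type admits a compact Clifford--Klein form, then it admits a standard one.
\end{conj}

Our first result is that this fails over every non-Archimedean $F$, for an infinite family of symmetric spaces of absolutely simple groups.

\begin{thm}\label{thm:counter}
Let $F$ be non-Archimedean, let $E/F$ be a ramified quadratic extension, and let $c\in F^\times$ be an element that is not a norm from $E$. For $n\geq 3$, consider the quadratic form
\[
Q(x,u,y)=x_1y_1+\dots+x_ny_n+\mathrm{N}_{E/F}(u)
\]
on $V=F^n\oplus E\oplus F^n$, and the quadric $X=\{Q=c\}\simeq \SO(V)/\SO(v^\perp)$, where $v\in X$. Then $X$ admits a compact Clifford--Klein form, but no reductive subgroup of $\SO(V)$ acts properly and cocompactly on $X$.
\end{thm}

One example is the quadric $x_1y_1+x_2y_2+x_3y_3+u_1^2+3u_2^2=2$ in $\Q_3^8$.

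Two special cases of Conjecture~\ref{conj} are singled out in \cite{Kob22}. The first is the space form conjecture. It concerns the hyperboloids
\[
\mathbf{H}^{p,q}(F)=\{x\in F^{p+q+1}: x_1^2+\dots+x_p^2-x_{p+1}^2-\dots-x_{p+q+1}^2=-1\},
\]
regarded as homogeneous spaces of special orthogonal groups. For $p,q\geq1$, it predicts that $\mathbf{H}^{p,q}(\R)$ has a compact Clifford--Klein form only when $(p,q)$ is $(2k,1)$, $(4k,3)$ or $(8,7)$. Over $\Q_2$ we can decide the question, and the answer is quite different.

\begin{thm}\label{thm:spaceform}
Let $p+q\geq 6$. Then $\mathbf{H}^{p,q}(\Q_2)$ admits a compact Clifford--Klein form if and only if one of the following holds:
\begin{enumerate}
\item[\textup{(i)}] $p-q\equiv 3$ or $4 \pmod 8$.
\item[\textup{(ii)}] $p-q\equiv 1$ or $2\pmod 8$, and $q$ is odd.
\end{enumerate}
\end{thm}

The second special case says that $\SL(n)/\SL(m)$ has no compact Clifford--Klein form for $n>m\geq2$. This one holds over every $F$, and in a stronger form. We write $\rank_F$ for the dimension of a maximal split torus and $N_S(H)$ for the normalizer of $H$ in $S$.

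\begin{thm}\label{thm:volume}
Let $F$ be Archimedean or not, and let $H\subsetneq S\subset G$ be connected reductive groups. Assume that $S$ is almost $F$-simple, that the derived group of $H$ is noncompact, and that
\[
\rank_F N_S(H)=\rank_F S .
\]
Then every Clifford--Klein form of $G/H$ has infinite volume.
\end{thm}

\begin{cor}\label{cor}
The following spaces have no Clifford--Klein form of finite volume:
\begin{enumerate}
\item[\textup{(1)}] $\SL(n,D)/\SL(m,D)$ for $n>m\geq2$, where $D$ is a finite-dimensional division algebra over $F$, and $\Sp(2n,F)/\Sp(2m,F)$ for $n>m\geq1$.
\item[\textup{(2)}] More generally, $G/[M,M]$, where $M$ is a proper Levi subgroup of an almost $F$-simple group $G$ and $[M,M]$ is noncompact.
\item[\textup{(3)}] The real spaces $\SO(p+r,q+s)/\SO(p,q)$ for $p,q,r,s\geq1$ and $p+q\geq3$, and their analogues for $\SU$ and $\Sp$.
\end{enumerate}
\end{cor}

Indeed, one takes $S=G$ in (1) and (2), and $S=\SO(p+1,q+1)$ or its analogue in (3).

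\begin{rem}
Conjecture~\ref{conj} and the space form conjecture for $F=\R$ are not settled here. Theorem~\ref{thm:counter} shows that a proof of the former has to use something special to $\R$. For instance, when $p$ and $q$ are odd, $\mathbf{H}^{p,q}(\R)$ is excluded by Kobayashi's rank inequality, proved by cohomological methods by Morita \cite{Mor19} and Tholozan \cite{Tho15}. If moreover $p-q\equiv2\pmod 8$ and $p+q\geq 6$, the same equation defines a space with compact Clifford--Klein forms over $\Q_2$.
\end{rem}

\begin{rem}
The earlier work closest to Theorems~\ref{thm:counter} and \ref{thm:spaceform} is that of Kassel \cite{Kas10}. She described the compact Clifford--Klein forms of non-Archimedean group manifolds of rank one, among them the three-dimensional quadric $\SL(2,F)$. These spaces all have standard forms.
\end{rem}

\begin{rem}
The nonexistence of \emph{compact} Clifford--Klein forms of $\SL(n,\R)/\SL(m,\R)$ was recently established by Kassel--Morita--Tholozan \cite{KMT26} and Kassel--Tholozan \cite{KT24}, after many partial results (e.g.\ \cite{Zim94}, \cite{LZ95}, \cite{Ben96}, \cite{Tho15}). Their proofs use sphere bundles and Anosov representations, and depend on compactness. Theorem~\ref{thm:volume} gives an independent proof. The finite-volume problem is raised in \cite[\S1.1]{Con13}, where it is noted that a few of the older arguments extend to it. Our proof borrows from Margulis \cite{Mar97} the idea of integrating a matrix coefficient of $L^2(\Gamma\bs G)$ over $H$. It also uses a contraction inequality of the kind found in \cite{EM04}.
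\end{rem}

Section~\ref{sect:quad} introduces certain valuations on a quadratic space and the subsets of the null cone that they define. Section~\ref{sect:Cartan} recalls facts on Cartan projections and proves three lemmas needed for Theorem~\ref{thm:volume}. In Section~\ref{sect:main} we give a criterion for a quadric to have a compact Clifford--Klein form, and then prove the three theorems.

\section{Preliminaries on quadratic spaces}\label{sect:quad}

In this section $F$ is non-Archimedean, with normalized valuation $\ord$, uniformizer $\varpi$ and residue field $\FF$. Let $(V,Q)$ be a nondegenerate quadratic space of Witt index $n\geq1$. We write
\[
V=F^n\oplus U\oplus F^n,\qquad Q(x,u,y)=x_1y_1+\dots+x_ny_n+Q(u),
\]
with $U$ anisotropic. Let $(e_i)$ and $(f_i)$ be the standard bases of the first and the last summand. Put $B(v,w)=Q(v+w)-Q(v)-Q(w)$, and
\[
N=\{v\neq0:Q(v)=0\},\qquad X_c=\{v:Q(v)=c\}\quad(c\in F^\times).
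\]
The quadric $X_c$ is noncompact, and $\SO(V)$ acts transitively on it by Witt's theorem.

\subsection{Valuations}

For $u,u'\in U$ we have $2\ord B(u,u')\geq\ord Q(u)+\ord Q(u')$. Otherwise $u$ and $u'$ would be linearly independent, and Hensel's lemma would give a root of $t\mapsto Q(u+tu')$. It follows that, for $\beta\in\R^n$, the function
\[
\nu(x,u,y)=\min_i\bigl\{\ord x_i+\beta_i,\ \tfrac12\ord Q(u),\ \ord y_i-\beta_i\bigr\}
\]
satisfies $\nu(tv)=\ord t+\nu(v)$, $\nu(v+w)\geq\min\{\nu(v),\nu(w)\}$, and
\begin{equation}\label{eq:val}
\ord B(v,w)\geq\nu(v)+\nu(w),\qquad \ord Q(v)\geq2\nu(v).
\end{equation}
We call $\nu$ the valuation of weight $\beta$. Such valuations are the points of an apartment in the building of $\OO(V)$ (\cite{BT87}). The function $\nu$ is locally constant on $V\smallsetminus\{0\}$, and the sets $\{\nu\geq\ell\}$ are compact and open. The stabilizer of $\nu$ in $\OO(V)$ acts on the $\FF$-vector spaces
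\[
\gr_\ell V=\{\nu\geq\ell\}/\{\nu>\ell\}.
\]
The \emph{leading term} of $v\neq0$ is its class in $\gr_{\nu(v)}V$.

\begin{lem}\label{lem:elements}
The following elements of $\OO(V)$ preserve $\nu$:
\begin{enumerate}
\item[\textup{(1)}] The reflection $v\mapsto v-B(v,w)Q(w)^{-1}w$, if $w\neq0$ and $\ord Q(w)=2\nu(w)$.
\item[\textup{(2)}] The Eichler transformation
\[
\tau_{f,w}(v)=v+B(v,f)w-B(v,w)f-Q(w)B(v,f)f,
\]
if $Q(f)=B(f,w)=0$ and $\nu(f)+\nu(w)\geq0$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:val}, these maps do not decrease $\nu$. Their inverses are maps of the same kind, since $\tau_{f,w}^{-1}=\tau_{f,-w}$.
\end{proof}

\subsection{Tiles in the null cone}\label{subsect:tiles}

Fix an integer $m\geq1$ and $\alpha\in(\frac1m\Z)^n$, and put $\ep=\frac1{2m}$. For $s\in\Z$, let $\nu_s$ be the valuation of weight $(\alpha_i+s\ep)_i$, let $K_s$ be its stabilizer in $\OO(V)$, and put
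\[
T_s^{\pm}=\{v\in N:\nu_{s\pm1}(v)>\nu_s(v)\}.
\]

\begin{lem}\label{lem:tiles}
Let $v\in N$ and $s\in\Z$.
\begin{enumerate}
\item[\textup{(1)}] We have $\nu_s(v)\in s\ep+\frac1m\Z$ and $\nu_{s+1}(v)-\nu_s(v)=\pm\ep$.
\item[\textup{(2)}] We have $v\in T_s^+$ if and only if the leading term of $v$ for $\nu_s$ has only an $x$-component. The same holds for $T_s^-$ and the $y$-component.
\end{enumerate}
\end{lem}

\begin{proof}
Write $v=(x,u,y)$ and put
\[
a=\min_i(\ord x_i+\alpha_i)+s\ep,\qquad b=\min_i(\ord y_i-\alpha_i)-s\ep .
\]
Each of $a,b$ is infinite or lies in $s\ep+2\ep\Z$. Since $Q(u)=-\sum x_iy_i$, we have $\frac12\ord Q(u)\geq\frac12(a+b)$. Hence $\nu_{s+j}(v)=\min\{a+j\ep,\,b-j\ep\}$ for all $j$, and $u$ contributes to the leading term for $\nu_s$ only if $a=b$. In particular, $v\in T_s^+$ if and only if $a<b$, and $v\in T_s^-$ if and only if $b<a$. Both assertions follow.
\end{proof}

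We say that $\nu_s$ \emph{tiles} if $N$ is a disjoint union of finitely many $K_s$-translates of $T_s^+$, and $T_s^-$ is a $K_s$-translate of $T_s^+$.

\subsection{Totally isotropic subspaces}

\begin{lem}\label{lem:planes}
Let $\xi_1,\xi_2\subset V$ be totally isotropic $n$-planes with $\xi_1\cap\xi_2=0$. Then $(\xi_1\oplus\xi_2)^\perp$ is isometric to $U$. If $\xi_1\oplus\xi_2$ contains a totally isotropic $n$-plane meeting both $\xi_1$ and $\xi_2$ trivially, then $n$ is even.
\end{lem}

\begin{proof}
As $\xi_1$ is a maximal totally isotropic subspace, no nonzero vector of $\xi_2$ is orthogonal to it. Thus $\xi_1\oplus\xi_2$ is hyperbolic, and Witt cancellation gives the first assertion. A third plane as in the statement is the graph of an invertible alternating matrix of size $n$.
\end{proof}

A \emph{spread} of a quadratic space over a finite field is a family of maximal subspaces on which the form vanishes, such that each nonzero vector on which the form vanishes lies in exactly one of them.

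\begin{fact}[\cite{Dye77}, \cite{Tha81}]\label{fact:spread}
Let $\FF$ be a finite field of characteristic $2$, and let $\overline U$ be an anisotropic quadratic space over $\FF$ (so $\dim\overline U\leq2$). The orthogonal sum of $\overline U$ and $n$ hyperbolic planes has a spread if $\overline U\neq0$ or if $n$ is even.
\end{fact}

In the language of finite geometry, these are the parabolic quadrics, the elliptic quadrics, and the hyperbolic quadrics of even rank.

\section{Preliminaries on Cartan projections}\label{sect:Cartan}

Now $F$ is arbitrary, and $|\cdot|$ is its normalized absolute value. The notation $a\ll b$ means that $a$ is at most a constant multiple of $b$, and $a\asymp b$ means $a\ll b\ll a$.

\subsection{Spherical functions}

Let $S$ be a connected reductive group and $A$ a maximal split torus. Put $\fa=X_*(A)\otimes\R$. Let $\Phi\subset\fa^*$ be the set of roots, $m_\alpha$ their multiplicities, and $W$ the Weyl group. We fix a $W$-invariant inner product on $\fa$. A choice of positive roots determines a closed chamber $\fa^+$, a minimal parabolic subgroup $P$, a longest element $w_0\in W$, and the form $\rho=\frac12\sum_{\alpha>0}m_\alpha\alpha$.

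Evaluating cocharacters at a fixed element of $F$ of absolute value $>1$ gives a discrete cocompact subgroup of $A$. We write it as $\{a_\lambda:\lambda\in\Lambda_A\}$, where $\Lambda_A\subset\fa$ is a lattice and $|\omega(a_\lambda)|=e^{\omega(\lambda)}$ for every character $\omega$ of $A$.

The next statement collects standard results. See \cite[Ch.~6 and 8]{BQ16} and \cite[\S4.4]{BT72} for (1) and (3). For (2) and (4), see \cite{GV88} in the Archimedean case and \cite{Car79}, \cite{Wal03} otherwise.

\begin{fact}\label{fact:Cartan}
For a suitable maximal compact subgroup $K$ of $S$, the Cartan projection $\mu:S\to\fa^+$ and the Iwasawa cocycle $\sigma:S\times S/P\to\fa$ have the following properties.
\begin{enumerate}
\item[\textup{(1)}] The map $\mu$ is continuous and bi-$K$-invariant, $\mu(a_\lambda)\in W\lambda$, $\mu(g^{-1})=-w_0\mu(g)$, and
\[
\|\mu(g_1gg_2)-\mu(g)\|\leq\|\mu(g_1)\|+\|\mu(g_2)\|.
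\]
For each $r$ there is a compact set $C$ such that $\|\mu(g)-\mu(g')\|\leq r$ implies $g'\in CgC$.
\item[\textup{(2)}] There is a compact set $C$ such that the sets $Ca_\lambda C$, $\lambda\in\Lambda_A\cap\fa^+$, cover $S$ with bounded multiplicity, and $\vol(Ca_\lambda C)\asymp e^{2\rho(\lambda)}$.
\item[\textup{(3)}] The group $K$ is transitive on $S/P$, and $\sigma$ vanishes on $K\times S/P$. One has $\sigma(gg',\xi)=\sigma(g,g'\xi)+\sigma(g',\xi)$. If $\chi\in\fa^*$ is dominant, then $\chi(\mu(g))=\max_\xi\chi(\sigma(g,\xi))$.
\item[\textup{(4)}] Put $\varphi_\chi(g)=\int_Ke^{-\chi(\sigma(g,kP))}\,dk$. Then $\varphi_{\rho-w\omega}=\varphi_{\rho-\omega}$ for $\omega\in\fa^*$ and $w\in W$. If $S$ is semisimple, then $\varphi_\rho(g)\ll e^{-\delta\|\mu(g)\|}$ for some $\delta>0$.
\end{enumerate}
\end{fact}

\begin{lem}\label{lem:contraction}
Let $S$ be semisimple. Let $\chi\in\fa^*$ be dominant, with $\rho-\chi$ in the interior of the convex hull of $W\rho$. Then there is $\delta>0$ such that, uniformly in $a,g\in S$,
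\[
\int_K\int_Ke^{-\chi(\mu(akgk'a^{-1}))}\,dk\,dk'\ll e^{-\delta\|\mu(a)\|}\,e^{-\chi(\mu(g))}.
\]
\end{lem}

\begin{proof}
Choose $\xi$ with $\chi(\sigma(g,\xi))=\chi(\mu(g))$. By Fact~\ref{fact:Cartan}~(3), we have $\chi(\mu(akg))\geq\chi(\sigma(a,kg\xi))+\chi(\mu(g))$. Hence
\[
\int_Ke^{-\chi(\mu(akg))}\,dk\leq\varphi_\chi(a)\,e^{-\chi(\mu(g))}.
\]
By assumption, $\chi$ is a convex combination of $\rho$ and the forms $\rho-w\rho$, in which $\rho$ has a coefficient $\theta>0$. Since $\varphi_{\rho-w\rho}=\varphi_0=1$, H\"older's inequality gives $\varphi_\chi\leq\varphi_\rho^\theta$. The form $-w_0\chi$ satisfies the same assumptions as $\chi$. Passing to inverses, we therefore get the same bound for the integral over $k'$. The lemma now follows from the decay of $\varphi_\rho$.
\end{proof}

\subsection{Two lemmas on root systems}\label{subsect:roots}

\begin{lem}\label{lem:reflect}
For each $\chi\in\fa^*$ there is $c_1>0$ with the following property. For every $Y\in\fa$, the maximum of $\chi$ on $WY$ is attained at a point $Y'$ with $\|Y'-Y\|\leq c_1\,\chi(Y'-Y)$.
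\end{lem}

\begin{proof}
If no root $\alpha$ satisfies $\chi(\alpha^\vee)>0>\alpha(Y)$, then $\chi$ and $Y$ are dominant for a common choice of positive roots, and we take $Y'=Y$. Otherwise, replace $Y$ by $Y-\alpha(Y)\alpha^\vee$. This moves $Y$ by $|\alpha(Y)|\,\|\alpha^\vee\|$ and increases $\chi(Y)$ by $|\alpha(Y)|\,\chi(\alpha^\vee)$. The ratio of these two numbers takes finitely many values, and the process stops because $WY$ is finite.
\end{proof}

Let $H\subsetneq S$ be as in Theorem~\ref{thm:volume}, and choose $A$ inside $N_S(H)$. Then $HA$ is reductive and has the same derived group as $H$. Hence $A_H=(A\cap H)^\circ$ is a maximal split torus of $H$, and $A$ is an almost direct product $A_HZ$, where $Z$ centralizes $H$.

Let $\Phi_H\subset\Phi$ be the set of roots of $A$ in the Lie algebra $\fh$, and let $W_H\subset W$ be its Weyl group. Let $n_\alpha\leq m_\alpha$ be the multiplicity of $\alpha\in\Phi$ in $\fh$. By assumption $\Phi_H\neq\varnothing$. Choose positive roots $\Phi_H^+$ and put
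\begin{equation}\label{eq:chi}
\chi=\sum_{\alpha\in\Phi_H^+}n_\alpha\alpha .
\end{equation}
Then choose the positive roots of $\Phi$ so that $\chi$ is dominant. They include $\Phi_H^+$, because $\langle\chi,\alpha\rangle>0$ for $\alpha\in\Phi_H^+$.

\begin{lem}\label{lem:interior}
The form $\rho-\chi$ lies in the interior of the convex hull of $W\rho$.
\end{lem}

\begin{proof}
For $Y\in\fa$ we have $\max_w(w\rho)(Y)=\frac12\sum_{\alpha>0}m_\alpha|\alpha(Y)|$. Therefore
\[
\max_w(w\rho)(Y)-(\rho-\chi)(Y)=\sum_{\alpha>0}\bigl(n_\alpha\,\alpha(Y)^++(m_\alpha-n_\alpha)\,\alpha(Y)^-\bigr),
\]
where $t^\pm=\max\{\pm t,0\}$. We must show that this is positive for $Y\neq0$. Suppose that it vanishes. Then, for $\alpha>0$,
\begin{equation}\label{eq:signs}
\alpha(Y)\leq0\ \text{ if } n_\alpha>0,\qquad \alpha(Y)\geq0\ \text{ if } m_\alpha>n_\alpha .
\end{equation}

Let $\Phi_i$ be the irreducible components of $\Phi_H$, let $\fa_i\subset\fa$ be the span of the coroots of $\Phi_i$, and write $\chi=\sum\chi_i$ accordingly. The form
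\[
b(Y_1,Y_2)=\sum_{\alpha>0}(m_\alpha-n_\alpha)\,\alpha(Y_1)\,\alpha(Y_2)
\]
is $W_H$-invariant and positive semidefinite. Each $\fa_i$ is an absolutely irreducible $W_H$-module that occurs once in $\fa$. Hence $b=b_i\langle\cdot,\cdot\rangle$ on $\fa_i\times\fa$, with $b_i\geq0$.

In fact $b_i>0$. Otherwise, every root that is nonzero on $\fa_i$ has $m_\alpha=n_\alpha$, and so lies in $\Phi_i$. As $\Phi$ is irreducible, this forces $\Phi=\Phi_i$, and $\fh$ contains all the root spaces of the simple Lie algebra $\fs$. These generate $\fs$, which contradicts $H\neq S$.

Let $Y_\chi\neq0$ be the dominant vector dual to $\chi$. By \eqref{eq:signs}, every term in the sum defining $b(Y_\chi,Y)$ is nonnegative. On the other hand, $b(Y_\chi,Y)=\sum_ib_i\chi_i(Y)$, and every $\chi_i(Y)$ is nonpositive. So all these terms vanish. It follows that $\alpha(Y)=0$ for $\alpha\in\Phi_H$, that $Y$ is dominant, and that $\alpha(Y_\chi)\alpha(Y)=0$ for all $\alpha\in\Phi$. The highest root is positive on every nonzero dominant vector, so $Y=0$.
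\end{proof}

\subsection{Subgroups with a gap in their singular values}

Let $F$ be non-Archimedean. Write $g\in\SL(d,F)$ as $k\operatorname{diag}(t_1,\dots,t_d)\,k'$, where $k,k'$ are invertible integral matrices and $|t_1|\geq\dots\geq|t_d|$. The numbers $s_i(g)=|t_i|$ are the singular values of $g$. Let $U_n(g)$ be the span of the first $n$ columns of $k$. The following is a theorem of Kapovich, Leeb and Porti on uniformly regular quasi-isometric embeddings, applied to the building of $\SL(d,F)$. We use it only for the ``only if'' part of Theorem~\ref{thm:spaceform}.

\begin{fact}[{\cite[Th.~1.4]{KLP18}}]\label{fact:KLP}
Let $n\leq d/2$, and let $\Gamma\subset\SL(d,F)$ be finitely generated, with word length $|\cdot|$. Suppose that $s_n(\gamma)/s_{n+1}(\gamma)\gg e^{\delta|\gamma|}$ for some $\delta>0$. Then $\Gamma$ is word hyperbolic. Moreover, there are $n$-planes $\xi(z)$, $z\in\partial\Gamma$, such that $\xi(z)\cap\xi(z')=0$ for $z\neq z'$, and $U_n(\gamma_j)\to\xi(z)$ whenever $\gamma_j\to z$.
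\end{fact}

\section{Main theorems}\label{sect:main}

In Sections~\ref{subsect:criterion}--\ref{subsect:spaceform}, the field $F$ is non-Archimedean and the notation is that of Section~\ref{sect:quad}.

\subsection{A criterion for existence}\label{subsect:criterion}

\begin{prop}\label{prop:criterion}
Suppose that $\nu_0$ and $\nu_1$ tile, for some choice of $m$ and $\alpha$. Let $c\in F^\times$ with $c\notin Q(U)$. Then a finitely generated free discrete subgroup of $\SO(V)$ acts properly, freely and cocompactly on $X_c$.
\end{prop}

\begin{proof}
\emph{Step 1: a tree of valuations.}
By assumption, there are finite families $(a_i)_{i\in I}$ in $K_0$ and $(b_j)_{j\in J}$ in $K_1$ with
\begin{equation}\label{eq:partition}
N=\bigsqcup_{i\in I}a_iT_0^+=\bigsqcup_{j\in J}b_jT_1^- .
\end{equation}
Consider the complete bipartite graph in which the edge $(i,j)\in I\times J$ joins a vertex $j$ of type $0$ to a vertex $i$ of type $1$. Let $\mathcal T$ be its universal cover and $\Pi$ the deck group, which is finitely generated and free. Each edge $e$ of $\mathcal T$ has a label $(i(e),j(e))$.

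Fix an edge $e_0$. Since $\mathcal T$ is a tree, there is a unique map $e\mapsto g_e\in\OO(V)$ with $g_{e_0}=1$ such that $g_ea_{i(e)}^{-1}$ depends only on the endpoint of $e$ of type $0$, and $g_eb_{j(e)}^{-1}$ depends only on the endpoint of type $1$. By uniqueness, $g_{\gamma e}=\pi(\gamma)g_e$ for a homomorphism $\pi:\Pi\to\OO(V)$.

For a vertex $z$ of type $s$, put $\nu_z=\nu_s\circ g_e^{-1}$, where $e$ is an edge at $z$. This does not depend on $e$, and $\nu_{\gamma z}=\nu_z\circ\pi(\gamma)^{-1}$. By \eqref{eq:partition} and Lemma~\ref{lem:tiles}~(1), every $v\in N$ has the following property at every vertex $z$:
\begin{itemize}
\item[($\ast$)] Exactly one neighbour $z'$ of $z$ has $\nu_{z'}(v)=\nu_z(v)+\ep$. All other neighbours have $\nu_{z'}(v)=\nu_z(v)-\ep$.
\end{itemize}

\emph{Step 2: cocompactness.}
The functions $\nu_{z'}-\nu_z$ are locally constant on the compact space $\mathbb P(V)$. Thus ($\ast$) holds at $z$ on an open neighbourhood of $\mathbb P(N)$. Outside this neighbourhood, the function $\ord Q-2\nu_z$ is bounded. There are finitely many $\Pi$-orbits of vertices. So there is $M$ such that ($\ast$) holds for $v\in X_c$ at $z$ whenever $\nu_z(v)<-M$. Put
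\[
\Omega_z=\{v\in X_c:\nu_z(v)\geq-M\}.
\]
These sets are compact and open in $X_c$, and $\Omega_{\gamma z}=\pi(\gamma)\Omega_z$. They cover $X_c$: as long as $v\notin\Omega_z$, we can increase $\nu_z(v)$ by $\ep$ by moving to a neighbour. Hence $\Pi$ acts cocompactly on $X_c$.

\emph{Step 3: properness.}
It suffices to show that $\Omega_z\cap\Omega_{z'}=\varnothing$ when $z$ and $z'$ are far enough apart. Note first that a point $v\in\Omega_z\cap\Omega_{z'}$ lies in $\Omega_{z''}$ for every vertex $z''$ of the segment $[z,z']$. Otherwise ($\ast$) would fail at a vertex of this segment where $\nu_{z''}(v)$ is minimal.

Suppose that there are arbitrarily long such segments. Translate their midpoints into a fixed finite set and pass to a limit. We obtain a bi-infinite geodesic $(z_k)_{k\in\Z}$ and a point $v\in\bigcap_k\Omega_{z_k}$. The sets
\[
\{w\in N:\nu_{z_{k+1}}(w)>\nu_{z_k}(w)\}\cup\{0\}
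\]
are closed, and by ($\ast$) they decrease with $k$. Each is a translate of $T_0^+\cup\{0\}$ or $T_1^-\cup\{0\}$, so it contains a totally isotropic $n$-plane. By compactness of the Grassmannian, some such plane $\xi^+$ lies in all of them. Reversing the geodesic gives a plane $\xi^-$, and $\xi^+\cap\xi^-=0$.

For $w\in\xi^\pm$ and all $k\in\Z$, \eqref{eq:val} gives
\[
\ord B(v,w)\geq\nu_{z_k}(v)+\nu_{z_k}(w)\geq-M+\nu_{z_0}(w)\pm k\ep .
\]
Hence $v\in(\xi^+\oplus\xi^-)^\perp$. By Lemma~\ref{lem:planes}, $c=Q(v)\in Q(U)$, a contradiction.

Thus $\Pi$ acts properly. As $\Pi$ is torsion-free, the action is free, and $\pi$ is injective with discrete image. The group $\pi(\Pi)\cap\SO(V)$ has the required properties.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:counter}}

Here $U=E$, with the norm form. By Proposition~\ref{prop:criterion}, the theorem follows from the next two lemmas. The point of the first is to spread the weights evenly over $\R/\Z$. The leading terms of null vectors of a given valuation then lie on a projective line or on a conic, and both have $|\FF|+1$ points.

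\begin{lem}
Take $m=n$ and $\alpha_i=i/n$. Then $\nu_s$ tiles for every $s$.
\end{lem}

\begin{proof}
Put $\beta_i=\nu_s(e_i)=(2i+s)/2n$. These numbers represent the classes of $s\ep+\frac1n\Z$ modulo $\Z$. Define an involution $i\mapsto i'$ of $\{1,\dots,n\}$ by $\beta_i+\beta_{i'}\in\Z$. Thus $i=i'$ if and only if $\beta_i\in\frac12\Z$. Since $E/F$ is ramified, $\nu_s(E^\times)=\frac12\Z$, and $E$ contributes one dimension to $\gr_\ell V$ for each $\ell\in\frac12\Z$. There are two cases.
\begin{itemize}
\item If $i\neq i'$, put $f_i^\sharp=w_i=\varpi^{\beta_i+\beta_{i'}}f_{i'}$. Then $e_i,f_i^\sharp$ give a basis of $\gr_{\beta_i}V$.
\item If $i=i'$, choose $w_i\in E$ with $\nu_s(w_i)=\beta_i$, and put $f_i^\sharp=Q(w_i)f_i$. Then $e_i,w_i,f_i^\sharp$ give a basis of $\gr_{\beta_i}V$.
\end{itemize}
Let $t$ run through integral representatives of $\FF$, and put
\[
g_t=\prod_{i\leq i'}\tau_{f_i,\,tw_i},
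\]
the product being taken in any order. By Lemma~\ref{lem:elements}~(2), each factor lies in $K_s$. The factor with index $i$ moves vectors only by combinations of $f_i$ and $w_i$, so it acts trivially on $\gr_{\beta_j}V$ for $j\neq i,i'$. Hence the leading term of $g_te_i$ is
\[
e_i\pm tf_i^\sharp\quad(i\neq i'),\qquad e_i+tw_i-t^2f_i^\sharp\quad(i=i'),
\]
where the sign is that of $i'-i$. Finally, let $g_\infty\in K_s$ be the map that fixes $E$ and exchanges $e_i$ with $f_i^\sharp$ for every $i$. It sends $T_s^+$ to $T_s^-$.

Let $v\in N$. By Lemma~\ref{lem:tiles}~(1), we may rescale $v$ so that $\nu_s(v)=\beta_i$ for some $i$. By Lemma~\ref{lem:tiles}~(2), $v$ lies in $g_tT_s^+$ if and only if its leading term is proportional to that of $g_te_i$. If $i\neq i'$, this clearly happens for exactly one $t\in\FF\cup\{\infty\}$. If $i=i'$, write the leading term of $v$ as $t_0e_i+t_1w_i+t_2f_i^\sharp$. From $Q(v)=0$ and \eqref{eq:val} we get $t_0t_2+t_1^2=0$. The points of this conic are $[1:t:-t^2]$ and $[0:0:1]$, so again there is exactly one $t$. Thus $N=\bigsqcup_tg_tT_s^+$.
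\end{proof}

\begin{lem}
If $\dim U=2$ and $n\geq3$, no reductive subgroup $L$ of $\SO(V)$ acts properly and cocompactly on $X_c$.
\end{lem}

\begin{proof}
Suppose that $L$ does. We may assume that $L$ is connected. Let $\lambda$ be a nontrivial cocharacter of $L$ defined over $F$, and decompose $V=V^+\oplus V^0\oplus V^-$ by the sign of its weights. The space $V^0$ is nondegenerate. If it were isotropic, it would meet $X_c$, and the action would not be proper. Hence $V^0$ is anisotropic, so $\dim V^0=2$ and $\dim V^\pm=n$.

A split torus of dimension at least $2$ has a nontrivial cocharacter that kills a given nonzero weight, and the corresponding weight vectors are isotropic. So $\rank_FL\leq1$. Since $X_c$ is noncompact, $\rank_FL=1$. Thus the image $A$ of $\lambda$ is a maximal split torus of $L$.

We claim that
\begin{equation}\label{eq:cover}
N\subset LV^+\cup LV^- .
\end{equation}
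Given $v\in N$, choose $v'\in N$ with $B(v,v')=1$. Then $rv+cr^{-1}v'\in X_c$ for all $r\in F^\times$. By cocompactness and Fact~\ref{fact:Cartan}~(2), this point can be written as $k\lambda(t)\omega$, with $k\in L$ and $\omega\in X_c$ in fixed compact sets. The projection of $\lambda(t)\omega$ to $V^0\oplus V^-$ is bounded if $|t|\geq1$, and its projection to $V^+\oplus V^0$ is bounded if $|t|\leq1$. Dividing by $r$ and letting $|r|\to\infty$ along a subsequence proves \eqref{eq:cover}.

Let $\fl^+$ be the sum of the positive weight spaces of $\lambda$ in the Lie algebra $\fl$. Each of $V^\pm$ is stable under a parabolic subgroup of codimension $\dim\fl^+$. Since $\dim N=2n+1$, \eqref{eq:cover} gives $\dim\fl^+\geq n+1\geq4$.

Write $\fl^+=\fl_\alpha\oplus\fl_{2\alpha}$, where $\alpha$ is the simple root. Let $h\in\operatorname{Lie}A$ satisfy $\alpha(h)=2$. By the graded Jacobson--Morozov theorem, each nonzero $Y\in\fl_\alpha$ belongs to an $\mathfrak{sl}_2$-triple $(Y,h_Y,Y')$ with $Y'\in\fl_{-\alpha}$. The element $h_Y$ is tangent to a split torus that centralizes $A$. Hence $h_Y\in\operatorname{Lie}A$, and so $h_Y=h$.

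Let $V[j]$ be the eigenspaces of $h$. If $V[-2]=0$, then $V^+\oplus V^-$ is the sum of the $V[j]$ with $j$ odd, and is therefore $L$-stable. This contradicts \eqref{eq:cover}, because $N$ spans $V$. So there is a nonzero $w\in V[-2]$. By $\mathfrak{sl}_2$-theory, $Yw\neq0$ for every nonzero $Y\in\fl_\alpha$. Thus $\dim\fl_\alpha\leq\dim V[0]=2$. Also $\operatorname{ad}Y:\fl_\alpha\to\fl_{2\alpha}$ is surjective and kills $Y$, so $\dim\fl_{2\alpha}\leq1$. Therefore $\dim\fl^+\leq3$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:spaceform}}\label{subsect:spaceform}

We need a second tiling and an obstruction.

\begin{lem}\label{lem:dyadic}
Let $\FF$ have characteristic $2$. Suppose that $n$ is even, or that $\ord Q$ takes both even and odd values on $U\smallsetminus\{0\}$. Take $m=1$ and $\alpha=0$. Then $\nu_0$ and $\nu_1$ tile.
\end{lem}

\begin{proof}
Let $s\in\{0,1\}$, and let $\overline V=\gr_{s/2}V$ for the valuation $\nu_s$. By \eqref{eq:val}, $\varpi^{-s}Q$ induces a quadratic form $\overline Q$ on $\overline V$. It is the sum of $n$ hyperbolic planes and the anisotropic space $\gr_{s/2}U$. By Fact~\ref{fact:spread}, it has a spread.

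By Lemma~\ref{lem:tiles}, each $v\in N$ can be rescaled so that its leading term is a nonzero vector of $\overline V$, on which $\overline Q$ vanishes. The sets $T_s^\pm$ correspond to two maximal totally isotropic subspaces of $\overline V$. It therefore suffices to show that $K_s$ acts transitively on such subspaces.

Let $\xi\neq\xi'$ be two of them. By maximality, there are $w\in\xi$ and $w'\in\xi'$ that are not orthogonal, so $\overline Q(w-w')\neq0$. The reflection in $w-w'$ fixes $\xi\cap\xi'$ and sends $w$ to $w'$. It thus replaces $\xi$ by a subspace having a larger intersection with $\xi'$. By Lemma~\ref{lem:elements}~(1), this reflection lifts to $K_s$. Induction completes the proof.
\end{proof}

\begin{prop}\label{prop:obstruction}
The quadric $X_c$ has no compact Clifford--Klein form in either of the following cases:
\begin{enumerate}
\item[\textup{(1)}] $c\in Q(U)$.
\item[\textup{(2)}] $\dim U\leq1$, and $n\geq3$ is odd.
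\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $\Gamma\subset\SO(V)$ acts properly and that $X_c=\Gamma\Omega$ with $\Omega$ compact. For $t\in(F^\times)^n$, let $a(t)$ multiply $x_i$ by $t_i$ and $y_i$ by $t_i^{-1}$, and fix $U$. There is a compact set $C\subset\OO(V)$ such that every $g\in\SO(V)$ can be written as
\begin{equation}\label{eq:KAK}
g=k\,a(t)\,k',\qquad k,k'\in C,\quad|t_1|\geq\dots\geq|t_n|\geq1 .
\end{equation}
In case (1), all the $a(t)$ fix a point $o\in X_c$. Then every $g$ maps a point of $C^{-1}o$ into $Co$, so $\Gamma$ is finite, which is absurd. This is the Calabi--Markus phenomenon (\cite{Kob89}).

Consider case (2), with $c\notin Q(U)$. Let $d=\dim V$, and let $\|\cdot\|$ be the supremum norm on $V$. Fix a decomposition \eqref{eq:KAK} for each $g$. Put $\lambda_i(g)=\log|t_i|$ and $\Sigma(g)=\lambda_1(g)+\dots+\lambda_n(g)$. Then $s_i(g)\asymp e^{\lambda_i(g)}\asymp s_i(g^{-1})$ for $i\leq n$, and $s_{n+1}(g)\ll1$. The $x$-component does not vanish on $X_c$, so
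\begin{equation}\label{eq:lower}
\|g\omega\|\gg e^{\lambda_n(g)}\qquad(g\in\SO(V),\ \omega\in\Omega).
\end{equation}

\emph{Step 1: a divergent series.}
For the invariant measure on $X_c$, the set $\{\|v\|=R\}$ has volume $\gg R^{d-2}$ for all large $R\in|F^\times|$. Hence $\int_{X_c}\|v\|^{2-d}\,dv=\infty$. The projection $(x,u,y)\mapsto x$ is a submersion on $X_c$, and $d-2\geq n+1$. Using \eqref{eq:lower}, we get
\[
\int_{g\Omega}\|v\|^{2-d}\,dv\ll\int_{F^n}\max\bigl\{e^{\lambda_n(g)},|t_1x_1|,\dots,|t_nx_n|\bigr\}^{2-d}\,dx\ll e^{-\Sigma(g)-\lambda_n(g)}.
\]
Therefore
\begin{equation}\label{eq:diverge}
\sum_{\gamma\in\Gamma}e^{-\Sigma(\gamma)-\lambda_n(\gamma)}=\infty .
\end{equation}

\emph{Step 2: linear growth of $\lambda_n$.}
This step is the sharpness theorem of Kassel and Tholozan \cite{KT24}, for which we give a proof in our setting. Let $o=e_n+cf_n\in X_c$. Let $\gamma\in\Gamma$, decomposed as in \eqref{eq:KAK}. Since $\|\gamma^{-1}ko\|\ll e^{\lambda_n(\gamma)}$, properness shows that $\{\gamma:\lambda_n(\gamma)\leq R\}$ is finite for each $R$.

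Let $a'=a(1,\dots,1,t')$ with $|t'|=e^R$, and suppose that $\lambda_n(\gamma)\geq R$. We can write $ka'o=\gamma_1\omega$, with $\omega\in\Omega$ and with $\gamma_1$ in a finite subset of $\Gamma$ that depends only on $t'$. Then $\|\gamma^{-1}\gamma_1\omega\|\ll e^{\lambda_n(\gamma)-R}$. By \eqref{eq:lower},
\[
\lambda_n(\gamma_1^{-1}\gamma)\leq\lambda_n(\gamma)-R+O(1),
\]
with a constant independent of $R$. Fix $R$ so large that the right-hand side is at most $\lambda_n(\gamma)-1$. By induction, $\Gamma$ has a finite generating set for which
\begin{equation}\label{eq:sharp}
|\gamma|\leq\lambda_n(\gamma)+1 .
\end{equation}

Thus Fact~\ref{fact:KLP} applies. If $\gamma_j\to z\in\partial\Gamma$ and the factors $k_j$ in \eqref{eq:KAK} converge to $k$, then $\xi(z)=k\langle e_1,\dots,e_n\rangle$. In particular, $\xi(z)$ is totally isotropic. If moreover $v_j\to v$ and $\gamma_j^{-1}v_j$ is bounded, then the $y$-component of $k^{-1}v$ vanishes, that is,
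\begin{equation}\label{eq:perp}
v\perp\xi(z).
\end{equation}

\emph{Step 3: convergence.}
We shall prove that
\begin{equation}\label{eq:sphere}
\sum_{|\gamma|=\ell}e^{-\Sigma(\gamma)}\ll1\qquad(\ell\geq0).
\end{equation}
Together with \eqref{eq:sharp}, this contradicts \eqref{eq:diverge}. If $U=0$, then $\partial\Gamma$ has at most two points by Lemma~\ref{lem:planes}. So $\Gamma$ is virtually cyclic, and \eqref{eq:sphere} is clear.

Let $U=Fu$ and $X'=X_{Q(u)}$. Near $u$, the quadric $X'$ is a graph over the coordinates $(x,y)$. Consider the points of this graph at which all $|x_i|$ and $|t_iy_i|$ are small. They show that, for a large constant $M$,
\begin{equation}\label{eq:slab}
\vol\{v\in X':\|v\|\leq M,\ \|\gamma^{-1}v\|\leq M\}\gg e^{-\Sigma(\gamma)} .
\end{equation}
For $v\in X'$, put $\Gamma(v)=\{\gamma\in\Gamma:\|\gamma^{-1}v\|\leq M\}$.

We claim that there is $r$ such that, for every $v\in X'$ and every three elements of $\Gamma(v)$, one of their three Gromov products is at most $r$. If not, translate the centres of the offending triangles to the identity. This gives $v_j\in X'$ and triples in $\Gamma(v_j)$ that converge to three distinct points $z_1,z_2,z_3\in\partial\Gamma$. The norms $\|v_j\|$ are bounded below. So, after multiplication by bounded scalars, a subsequence of $(v_j)$ converges to some $v\neq0$. By \eqref{eq:perp}, the three planes $\xi(z_i)$ lie in the $2n$-dimensional space $v^\perp$. As $n$ is odd, this contradicts Lemma~\ref{lem:planes}, and the claim follows.

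Let $\|v\|\leq M$, so that $1\in\Gamma(v)$, and let $\ell>3r$. By the claim, two elements of $\Gamma(v)$ of length $\ell$ are at distance at most $2r$ or at least $2\ell-2r$. Three such elements cannot be pairwise at distance at least $2\ell-2r$, since their Gromov products would then be at least $\ell-2r>r$. Hence the number of elements of length $\ell$ in $\Gamma(v)$ is bounded independently of $v$ and $\ell$. Integrating over $v$ and using \eqref{eq:slab} gives \eqref{eq:sphere}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spaceform}]
We take $F=\Q_2$ and $c=-1$. Over $\Q_2$, the sum of four squares is anisotropic and is isometric to its negative. Let $k\in\{0,\dots,7\}$ be the residue of $p-q-1$ modulo $8$. Then $Q|_U$ is the sum of $k$ squares if $k\leq3$, and minus the sum of $8-k$ squares if $k\geq4$. In particular $-1\in Q(U)$ if and only if $k\geq4$. Since $\dim V\geq7$, we have $n\geq2$.

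For $k\geq4$, there is no compact form by Proposition~\ref{prop:obstruction}~(1). For $k=2,3$, the form $Q|_U$ takes the values $1$ and $2$, so a compact form exists by Lemma~\ref{lem:dyadic} and Proposition~\ref{prop:criterion}. For $k=0,1$, the same results give a compact form when $n$ is even, and Proposition~\ref{prop:obstruction}~(2) excludes one when $n$ is odd. In these last two cases $n=(p+q+1-k)/2\equiv q+1\pmod4$, so $n$ is even exactly when $q$ is odd.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:volume}}

The field $F$ is again arbitrary. We use the notation of Section~\ref{subsect:roots}. Thus $K$ and $\mu$ refer to $S$, and $\chi$ is given by \eqref{eq:chi}. Put $\Lambda_H=\Lambda_{A_H}$ and $\Lambda=\Lambda_H\oplus\Lambda_Z$, and choose $r$ so that every point of $\fa$ is within distance $r$ of $\Lambda$. The form $\chi$ vanishes on $\Lambda_Z$. Let $\Lambda_H^+$ be the set of elements of $\Lambda_H$ that are dominant for $\Phi_H^+$. By Fact~\ref{fact:Cartan}~(2) applied to $H$, there is a compact set $C\subset H$ such that the sets
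\[
H_\lambda=Ca_\lambda C\qquad(\lambda\in\Lambda_H^+)
\]
cover $H$ with bounded multiplicity and have volume $\asymp e^{\chi(\lambda)}$.

Let $\mathcal M=\Gamma\bs G/H$ be a Clifford--Klein form. We shall construct functions on $\mathcal M$ with integral $1$ and arbitrarily small $L^2$-norm. By the Cauchy--Schwarz inequality, this implies $\vol(\mathcal M)=\infty$.

\emph{Step 1: an unfolding identity.}
For a nonnegative $\phi\in C_c(G)$ and $a,g\in G$, put
\[
f^\phi_a(\Gamma xH)=\sum_{\gamma\in\Gamma}\int_H\phi(\gamma xha^{-1})\,dh,\qquad
D_\phi(g)=\sum_{\gamma\in\Gamma}\int_G\phi(x)\,\phi(\gamma xg)\,dx .
\]
The groups $G$ and $H$ are unimodular. Unfolding the integrals over $\mathcal M$ gives
\begin{equation}\label{eq:unfold}
\int_{\mathcal M}f_a^\phi=\int_G\phi,\qquad
\int_{\mathcal M}f_a^\phi f_b^\phi=\int_HD_\phi(ahb^{-1})\,dh .
\end{equation}
Since $\Gamma$ acts properly, $f_1^\phi$ is bounded. Hence, for every such $\phi$,
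\begin{equation}\label{eq:packing}
\sup_{a\in G}\int_HD_\phi(ah)\,dh<\infty .
\end{equation}
We also note the following. Given a compact set $C'\subset G$, choose $\psi\in C_c(G)$ with $\psi(x)\geq\phi(xg^{\pm1})$ for all $x\in G$ and $g\in C'$. Then
\begin{equation}\label{eq:smear}
D_\phi(g_1gg_2)\leq D_\psi(g)\qquad(g\in G,\ g_1,g_2\in C').
\end{equation}

\emph{Step 2: a bound for $D_\phi$ in every direction of $\fa$.}
Fix $\phi$ with $\int_G\phi=1$. For $\eta\in\Lambda$, put
\[
D^*(\eta)=\sup\{D_\phi(g):g\in S,\ \|\mu(g)-\mu(a_\eta)\|\leq r\},\qquad
\mathcal E(\eta)=e^{\chi(\eta)}D^*(\eta).
\]
Let $\zeta\in\Lambda_Z$, $\lambda\in\Lambda_H^+$ and $h\in H_\lambda$. Since $a_\zeta$ commutes with $H$, we have $a_\zeta h\in Ca_{\zeta+\lambda}C$. By Fact~\ref{fact:Cartan}~(1) and \eqref{eq:smear}, there is $\psi$, independent of $\zeta$, $\lambda$ and $h$, with $D^*(\zeta+\lambda)\leq D_\psi(a_\zeta h)$. Integrating over $h$ and applying \eqref{eq:packing} to $\psi$, we find that $\sum_{\lambda\in\Lambda_H^+}\mathcal E(\zeta+\lambda)$ is bounded independently of $\zeta$.

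The function $D^*$ is $W_H$-invariant, the group $W_H$ fixes $\Lambda_Z$, and $\chi(w\lambda)\leq\chi(\lambda)$ for $w\in W_H$ and $\lambda\in\Lambda_H^+$. Therefore
\begin{equation}\label{eq:summable}
\sup_{\eta\in\Lambda}\ \sum_{\lambda\in\Lambda_H}\mathcal E(\lambda+\eta)<\infty .
\end{equation}

\emph{Step 3: averaging.}
Take $a\in S$ with $T=\|\mu(a)\|\geq1$, and put $f=\int_Kf^\phi_{ak}\,dk$. By \eqref{eq:unfold}, $f$ has integral $1$, and
\[
\int_{\mathcal M}f^2=\int_HI(h)\,dh,\qquad\text{where}\quad
I(h)=\int_K\int_KD_\phi(akhk'a^{-1})\,dk\,dk' .
\]
All constants below are independent of $a$, $\lambda$ and $h$.

Fix $\lambda\in\Lambda_H^+$ and $h\in H_\lambda$, and let $g=akhk'a^{-1}$. By Fact~\ref{fact:Cartan}~(1), there is $Y\in W\mu(g)$ with $\|Y-\lambda\|\ll T$. Let $Y'$ be given by Lemma~\ref{lem:reflect}. As $\chi$ is dominant, $\chi(Y')=\chi(\mu(g))$. Choose $\eta\in\Lambda$, measurably in $(k,k')$, with $\|Y'-\lambda-\eta\|\leq r$. The projection $\fa\to\fa/W\simeq\fa^+$ is $1$-Lipschitz. So we have, for some constant $c_2$,
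\begin{align}
D_\phi(g)&\leq D^*(\lambda+\eta),\label{eq:a}\\
\chi(\mu(g))&=\chi(\lambda)+\chi(\eta)+O(1),\label{eq:b}\\
\|\eta\|&\leq c_1\bigl(\chi(\eta)+c_2T\bigr).\label{eq:c}
\end{align}
For \eqref{eq:c}, we used $\|\eta\|\leq r+\|Y'-Y\|+\|Y-\lambda\|$ and $\chi(Y'-Y)=\chi(\eta)+O(T)$.

Let $p(\eta)\leq1$ be the measure of the set of $(k,k')$ that give the value $\eta$. We bound $p(\eta)e^{-\chi(\eta)}$ in two ways. First, Lemmas~\ref{lem:contraction} and \ref{lem:interior} give
\[
\int_K\int_Ke^{-\chi(\mu(g))}\,dk\,dk'\ll e^{-\delta T}e^{-\chi(\mu(h))}\ll e^{-\delta T}e^{-\chi(\lambda)} .
\]
By \eqref{eq:b}, it follows that $p(\eta)e^{-\chi(\eta)}\ll e^{-\delta T}$. Second, \eqref{eq:c} gives $p(\eta)e^{-\chi(\eta)}\leq e^{c_2T-\|\eta\|/c_1}$. Fix $\theta\in(0,1)$ with $(1-\theta)\delta-\theta c_2\geq\delta/2$. A weighted geometric mean of the two bounds is
\[
p(\eta)e^{-\chi(\eta)}\ll e^{-\delta T/2}\,e^{-\theta\|\eta\|/c_1}.
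\]
By \eqref{eq:a}, we obtain, for $h\in H_\lambda$,
\[
I(h)\leq\sum_{\eta\in\Lambda}p(\eta)D^*(\lambda+\eta)
\ll e^{-\chi(\lambda)}\,e^{-\delta T/2}\sum_{\eta\in\Lambda}e^{-\theta\|\eta\|/c_1}\,\mathcal E(\lambda+\eta).
\]
Now integrate over $H_\lambda$, which has volume $\asymp e^{\chi(\lambda)}$, and sum over $\lambda$ using \eqref{eq:summable}. The result is
\[
\int_{\mathcal M}f^2\ll e^{-\delta T/2}\sum_{\eta\in\Lambda}e^{-\theta\|\eta\|/c_1}\ll e^{-\delta T/2}.
\]
Since $S$ is noncompact, $T$ can be taken arbitrarily large. Hence $\mathcal M$ has infinite volume.\qed

\end{document}
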